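\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\I{\mathbf{i}}
\def\one{\mathbf{1}}
\def\cS{\mathcal{S}}
\def\cK{\mathcal{K}}
\def\eps{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}
\title{Chebyshev--Markov inequalities for semi-algebraic sets\\ in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G\subset\R^n$ be defined by one polynomial inequality of degree $d$, and let $\nu$ be any positive measure that shares its moments up to order $N$ with the standard Gaussian measure $\gamma$. We prove that $|\nu(G)-\gamma(G)|\le C\,d\log(d+1)/\sqrt N$ with an absolute constant $C$. The estimate does not involve the dimension and is sharp except for the logarithm. In earlier dimension-free estimates the exponent of $N$ decayed exponentially with $d$. Boolean combinations of inequalities, bounded densities, and Lebesgue measure on a ball are covered as well. We deduce a quantitative form of finite determinateness, error bounds for the reconstruction of non algebraic shapes, and a dimension-free convergence rate for a moment-SOS hierarchy. The proof rests on a commutator estimate for truncated Hermite expansions.
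\end{abstract}

\section{Introduction}

This article asks how much of a distribution of mass in $\R^n$ is fixed by finitely many moments. Lasserre and Putinar \cite{LP} recovered a bounded sublevel set of a polynomial, weighted by the exponential of a polynomial, from an initial section of its moment sequence. They compared this finite determinateness with the moment rigidity of the Gaussian law, and they left open the error committed when the unknown shape is not algebraic. Results of that kind, including recent ones on truncated Gaussians \cite{VW}, assume that the unknown measure lies in a prescribed family. Without this assumption the basic question is quantitative: by how much can two positive measures with the same moments up to order $N$ disagree on a semi-algebraic set?

On the line the answer is given by the inequalities of Chebyshev, Markov and Stieltjes \cite{KS,KN}. For instance, a measure with Gaussian moments up to order $N$ gives every half-line its Gaussian mass up to $O(N^{-1/2})$. One cannot pass to a set $\{g>0\}$ by applying these inequalities to the values of $g$, because from degree three on the law of a Gaussian polynomial need not be determined by all of its moments \cite{Berg}.

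Dimension-free substitutes have been pursued in the theory of limited independence, first in degrees one and two \cite{DGJSV,DKN} and then in every degree by Kane \cite{Kane1}. The best general result known to us is the extension of Kane's theorem by Slot, Tiegel and Wiedmer \cite{STW}: for an error $\eps$ on $\{g>0\}$, with $\deg g=d$, it suffices to match moments up to order $C_d\,\eps^{-4d\cdot7^d}$. Polynomial bounds are available for sets that depend on few linear forms, and they grow with the number of forms \cite{KSV}. Approximation of the indicator in $L^1(\gamma)$ is possible in degree $d^2/\eps^2$, up to logarithms \cite{Kane2,PSW}, but it gives no control over a measure singular with respect to $\gamma$.

We prove that
\begin{equation}\label{order}
N\;=\;C\,\frac{d^2\log^2(d+1)}{\eps^2}
\end{equation}
is a sufficient order, in every dimension. Equivalently, there are polynomials $P_\pm$ of degree at most $N$ with
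\[
P_-\le\one_{\{g>0\}}\le P_+\quad\text{on }\R^n,\qquad\int(P_+-P_-)\,d\gamma\le\eps .
\]
The order $d^2/\eps^2$ is necessary already on the line. Section 2 contains the proof, for arbitrary Boolean combinations of $k$ inequalities, at the price of a factor $k^3$ in (\ref{order}). By the reduction of \cite{GKK}, the order (\ref{order}) also suffices for testable learning of polynomial threshold functions. Up to logarithms it meets the lower bound for ordinary agnostic learning by statistical queries \cite{DKPZ}, so the large gap left open in \cite{STW} is not inherent.

Section 3 returns to reconstruction. The moments up to order $N$ of any bounded density, relative to Gaussian measure or to Lebesgue measure on a ball, determine its mass on semi-algebraic sets with the same accuracy, among all positive measures. An arbitrary shape can therefore be reconstructed almost as well as it can be approximated by semi-algebraic sets of given degree. For a single inequality the estimate persists for pseudo-moments, which yields a dimension-free rate for the semidefinite hierarchy of \cite{HLS,Las}. Section 4 contains the lower bound and two illustrations.

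The main point of the proof is that a smoothly truncated Hermite expansion almost commutes with multiplication by $g$, with an error that is small {\it relative to the local size of $g$}. This bounds the error of approximation, at every point, by polynomials of small $L^2$ norm, and such norms depend only on the moments. We do not know whether the logarithm can be removed, and we do not claim that the dependence on $k$ is optimal. Neither the discrete cube nor arbitrary unions of components of $\{g\ne0\}$ are treated.

\section{Main result}

We write $\R[x]_N$ for the polynomials of degree at most $N$ on $\R^n$, and $\|\cdot\|$ for the norm of $L^2(\gamma)$. The length $|\cdot|$ of a vector or tensor is the Euclidean norm of the array of its entries, and $\I=\sqrt{-1}$. The letter $C$ denotes absolute constants.

Let $(H_\alpha)$, $\alpha\in\N^n$, be the orthonormal Hermite polynomials and let $L=x\cdot\nabla-\Delta$, so that $LH_\alpha=|\alpha|H_\alpha$. For a function $m$ on $\N$, the operator $m(L)$ multiplies $H_\alpha$ by $m(|\alpha|)$. It acts entrywise on tensors. We use three standard facts about polynomials $g,P$, see \cite{Janson}:
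\begin{align}
\|P\|_{L^4(\gamma)}&\le3^{r/2}\|P\|\qquad\text{if }\deg P\le r,\label{hyper}\\
\|\nabla^jP\|^2&=\sum_\alpha|\alpha|(|\alpha|-1)\cdots(|\alpha|-j+1)\,|\langle P,H_\alpha\rangle|^2,\label{grad}\\
\omega^L(gP)&=\sum_{j\ge0}\frac{(1-\omega^2)^j}{j!}\,(\omega^L\nabla^jg)\cdot(\omega^L\nabla^jP).\label{product}
\end{align}
The last identity is checked at once on the generating functions $\exp(a\cdot x-|a|^2/2)$, on which $\omega^L$ replaces $a$ by $\omega a$.

For $k,d\ge1$ let $\cS(k,d)$ be the class of sets
\[
G=\{x\in\R^n:\ (\sgn g_1(x),\dots,\sgn g_k(x))\in\Sigma\},
\]
where $g_i\in\R[x]_d$ and $\Sigma\subset\{-1,0,1\}^k$. We put
\[
\eps_N=C_0\,\frac{k^{3/2}\,d\log(d+1)}{\sqrt N},
\]
where $C_0$ is a sufficiently large absolute constant.

\subsection{General framework}

For a non constant polynomial $g$ define
\[
g^{(j,l)}=L(L-1)\cdots(L-l+1)\nabla^jg,\qquad
W_t(g)=\Big(\sum_{(j,l)\ne(0,0)}t^{2j+4l}\,|g^{(j,l)}|^2\Big)^{1/2}.
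\]
Here $g^{(j,0)}=\nabla^jg$, and $g^{(j,l)}=0$ for $j+l>\deg g$. The function $W_t(g)$ measures the variation of $g$ at the scale $t>0$. It is bounded below by a positive constant, since it includes the derivative of top order.

The first lemma says that this variation is usually smaller than $g$ itself. Its first order case is a form of Kane's strong anticoncentration \cite{Kane3}, from which we take the use of random circles. Higher derivatives were treated, with a higher power of the degree, by Kelley and Meka \cite{KM}.

\begin{lemma}\label{growth}
If $g$ is non constant and $\deg g\le D$, then $\gamma\{W_t(g)>|g|\}\le CDt$ for all $t>0$.
\end{lemma}

\begin{proof}
{\it Step 1.} Let $u$ be a real trigonometric polynomial of degree at most $D$, and let $\lambda>0$. We claim that, for normalized length on the circle,
\begin{equation}\label{circle}
\Prob\{|u'|>\lambda|u|\}\le12D/\lambda,\qquad\Prob\{|u''|>\lambda^2|u|\}\le24D/\lambda .
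\end{equation}
We may assume that $u\ne0$ and $\lambda\ge3D$. Write $u(v)=z^{-D}U(z)$ with $z=e^{\I v}$ and $\deg U\le2D$. With $a$ running over the zeros of $U$,
\[
\frac{u'}{\I u}=c+\overline{\Phi_1(z)}-\Phi_2(z),\qquad
\Phi_1=\sum_{|a|<1}\frac1{1-\bar az},\quad\Phi_2=\sum_{|a|\ge1}\frac1{1-z/a},
\]
where $c$ is a constant with $|c|\le D$. Both $\Phi_j$ have nonnegative real part in the disk, and $\Phi_1(0)+\Phi_2(0)\le2D$.

We now use Kolmogorov's argument. For $\kappa>0$, the real part of the bounded analytic function $\Phi_j/(\Phi_j+\kappa)$ is nonnegative, is at least $1/2$ where $|\Phi_j|\ge\kappa$, and has mean at most $\Phi_j(0)/\kappa$ on the circle. Hence $\Prob\{|\Phi_j|\ge\kappa\}\le2\Phi_j(0)/\kappa$. Taking $\kappa=\lambda/3$ gives the first inequality in (\ref{circle}). Applying it to $u$ and to $u'$ gives the second.

{\it Step 2.} Let $V$ be a polynomial map of degree at most $D$ from $\R^n$ to a Euclidean space. Then
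\begin{equation}\label{vector}
\gamma\{|\nabla V|>\lambda|V|\}+\gamma\{|LV|>\lambda^2|V|\}\le CD/\lambda .
\end{equation}
Indeed, let $x,y,\zeta$ be independent standard Gaussian vectors and put $u(v)=\zeta\cdot V(x\cos v+y\sin v)$. The law of $(u(v),u'(v),u''(v))$ does not depend on $v$. So the bounds (\ref{circle}) hold for the probabilities of the corresponding events at $v=0$.

For fixed $x$, the quantities $u(0),u'(0),u''(0)$ are polynomials of degree at most $3$ in $(y,\zeta)$. Their $L^2$ norms are $|V(x)|$, $|\nabla V(x)|$ and at least $|LV(x)|$, the last because the mean of $u''(0)$ over $y$ is $-\zeta\cdot LV(x)$. By (\ref{hyper}) and the Paley--Zygmund inequality, each has modulus at least half its norm with probability at least an absolute constant $c_0>0$. By Chebyshev's inequality, $|u(0)|\le c_1|V(x)|$ except with probability $c_0/2$, where $c_1=(2/c_0)^{1/2}$.

Thus $|\nabla V(x)|>\lambda|V(x)|$ implies $|u'(0)|>\lambda|u(0)|/(2c_1)$ with conditional probability at least $c_0/2$. The same holds for $LV$, $u''(0)$ and $\lambda^2$. This proves (\ref{vector}).

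{\it Step 3.} We may assume that $Dt\le1/4$. Collect all the derivatives into one vector, $V=(t^{j+2l}g^{(j,l)})_{j+l\le D}$, so that $|V|^2=g^2+W_t(g)^2$. Since $g^{(j,0)}=\nabla g^{(j-1,0)}$ and $g^{(j,l)}=(L-l+1)g^{(j,l-1)}$,
\[
W_t(g)\le t|\nabla V|+t^2|LV|+t^2D|V| .
\]
Apply (\ref{vector}) with $\lambda=1/(4t)$. Outside a set of measure $CDt$ the right side is at most $(\frac14+\frac1{16}+\frac1{16})|V|\le|V|/2$, and then $W_t(g)^2\le g^2/3$.
\end{proof}

The second lemma is the commutator estimate. No regularity of $f$ is required.

\begin{lemma}\label{comm}
Let $1\le D\le M$ be integers, $\Lambda=1+\frac12+\dots+\frac1D$ and $\theta=24\Lambda/\sqrt M$. There is a function $m:\N\to[0,1]$, with $m(0)=1$ and $m(r)=0$ for $r\ge M$, such that $K=m(L)$ satisfies
\[
\|g\,Kf-K(gf)\|\le\|f\,W_\theta(g)\|
\]
for every non constant $g\in\R[x]_D$ and every bounded complex Borel function $f$.
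\end{lemma}

\begin{proof}
We use the classical cutoff of \cite[Section 1.3]{Hormander}. Let $U_1,\dots,U_D$ be independent, with $U_p$ uniform on $[0,M/(p\Lambda)]$, and put $m(r)=\Prob\{U_1+\dots+U_D>r\}$. The lengths of the intervals add up to $M$. As a function of a real variable, $m$ is the convolution of a unit step with the densities of the $U_p$, and the derivative of the $p$-th density has total variation $2p\Lambda/M$. Therefore, for $p\le D$, the derivative of order $p$ of $m$, and hence its finite difference of order $p$, is bounded by
\begin{equation}\label{diff}
p!\,(2\Lambda/M)^p .
\end{equation}

Suppose first that $LP=rP$. Then $\omega^L\nabla^jP=\omega^{r-j}\nabla^jP$, while the binomial formula gives $\omega^L\nabla^jg=\sum_l(\omega-1)^lg^{(j,l)}/l!$. So (\ref{product}) becomes an identity of polynomials in $\omega$:
\[
\omega^L(gP)=\sum_{j\le r}\sum_l\frac{\omega^{r-j}(1-\omega^2)^j(\omega-1)^l}{j!\,l!}\;g^{(j,l)}\cdot\nabla^jP .
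\]
Apply to it the linear functional $\omega^p\mapsto m(p)$. Let $m_{j,l}(r)$ be the value of this functional on $\omega^{r-j}(1-\omega^2)^j(\omega-1)^l$, and put $m_{j,l}(r)=0$ for $r<j$. By linearity we obtain, for every polynomial $P$,
\begin{equation}\label{expansion}
K(gP)-g\,KP=\sum_{0<j+l\le D}\frac1{j!\,l!}\;g^{(j,l)}\cdot\nabla^j\big(m_{j,l}(L)P\big).
\end{equation}

Up to sign, $m_{j,l}(r)$ is a sum of $2^j$ finite differences of $m$ of order $j+l$. It vanishes for $r\ge M+j$, and $M+j\le2M$. By (\ref{grad}), (\ref{diff}) and $(j+l)!\le2^{j+l}j!\,l!$,
\[
\frac{\|\nabla^j(m_{j,l}(L)P)\|}{j!\,l!}
\le\Big(\frac{8\Lambda}M\Big)^j\Big(\frac{4\Lambda}M\Big)^l(2M)^{j/2}\|P\|
\le2^{-j-l}\,\theta^{j+2l}\,\|P\| .
\]
The operator $K$ is symmetric. Hence (\ref{expansion}) gives
\begin{align*}
\Big|\int\big(gKf-K(gf)\big)P\,d\gamma\Big|
&=\Big|\int f\,\big(K(gP)-gKP\big)\,d\gamma\Big|\\
&\le\|P\|\sum_{(j,l)\ne(0,0)}2^{-j-l}\theta^{j+2l}\,\|f\,g^{(j,l)}\| .
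\end{align*}
Since $\sum_{(j,l)\ne(0,0)}4^{-j-l}=7/9$, the last sum is at most $\|fW_\theta(g)\|$. It remains to take for $P$ the conjugate of the polynomial $gKf-K(gf)$.
\end{proof}

We can now state the main result.

\begin{thm}\label{main}
Let $n,N\ge1$ and $G\in\cS(k,d)$.

{\rm(a)} Every positive measure $\nu$ on $\R^n$ that has the same moments as $\gamma$ up to order $N$ satisfies
\[
|\nu(G)-\gamma(G)|\le\eps_N .
\]

{\rm(b)} There are $P_-,P_+\in\R[x]_N$ such that $P_-\le\one_G\le P_+$ on $\R^n$ and
\[
\int(P_+-P_-)\,d\gamma\le\eps_N .
\]
\end{thm}

The proof occupies the next two subsections.

\subsection{Separation of signs}

Constant polynomials can be removed from the description of $G$. So fix non constant $g_1,\dots,g_k\in\R[x]_d$ and write $g=(g_1,\dots,g_k)$. Fix also $M\ge2d$, and take $m$, $K$, $\theta$ from Lemma \ref{comm} with $D=2d$. Put
\[
b_i=\max\Big(\frac{W_\theta(g_i)}{|g_i|},\frac{W_\theta(g_i^2)}{g_i^2}\Big),\qquad
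\delta^2=k^{3/2}d\,\theta ,
\]
and let $\psi$ be the indicator of the set where $b_i\le k^{-1/2}$ for all $i$. On this set each $1/g_i$ is bounded.

For $0<\eta\le1$ we have $W_\theta\le\eta W_{\theta/\eta}$, so Lemma \ref{growth} gives $\gamma\{b_i>\eta\}\le Cd\theta/\eta$. Taking $\eta=k^{-1/2}$ and summing over $i$, and then integrating against $2\eta\,d\eta$ over $(0,k^{-1/2})$, we find
\begin{equation}\label{good}
\|1-\psi\|\le C\delta,\qquad\|b_i\psi\|\le C\delta/k .
\end{equation}

The argument will use very little about the measure $\nu$, and for Section 3.4 it is useful to record exactly what. A {\it model} is a measure space $(X,\nu)$ with real measurable functions $s=(s_1,\dots,s_k)$ and $\xi_\alpha$, $|\alpha|<M$, such that the following integrals exist and agree:
\begin{equation}\label{model}
\int_Xs_i^p\,\xi_\alpha\xi_\beta\,d\nu=\int g_i^p\,H_\alpha H_\beta\,d\gamma,
\qquad1\le i\le k,\quad0\le p\le4,\quad|\alpha|,|\beta|<M .
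\end{equation}
Any measure on $\R^n$ with Gaussian moments up to order $2M+4d$ gives a model, with $s=g$ and $\xi_\alpha=H_\alpha$. For $\nu=\gamma$ we call it the Gaussian model. The norm of $L^2(\nu)$ is written $\|\cdot\|_\nu$.

A function on $X$ is {\it universal} if, for some $i$, it is a linear combination of the functions $s_i^p\xi_\alpha$, $p\le2$, with coefficients that do not depend on the model. By (\ref{model}), its norm and its integral against each $\xi_\beta$ are the same in all models.

For $x\in X$ and $y\in\R^n$ put $\cK(x,y)=\sum_\alpha m(|\alpha|)\xi_\alpha(x)H_\alpha(y)$. Define
\[
\cK\varphi(x)=\int\cK(x,y)\varphi(y)\,d\gamma(y),\qquad
\cK_i^q\varphi(x)=\int\cK(x,y)\,q\Big(\frac{s_i(x)}{g_i(y)}\Big)\varphi(y)\,d\gamma(y).
\]
In the first formula $\varphi$ is bounded. In the second $|\varphi|\le\psi$, and $q(\sigma)$ is a polynomial of degree at most two. Both functions are universal. Clearly $\cK1=\xi_0$ and $\|\cK\varphi\|_\nu\le\|\varphi\|$.

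In the Gaussian model $\cK_i^{1-\sigma^p}\varphi=K\varphi-g_i^pK(\varphi/g_i^p)$. Apply Lemma \ref{comm} with $p=1,2$, and note that $(1-\sigma)^2=2(1-\sigma)-(1-\sigma^2)$. We obtain, in every model,
\begin{equation}\label{small}
\|\cK_i^q\varphi\|_\nu\le3\|b_i\varphi\|\qquad\text{for }q=1-\sigma,\quad1-\sigma^2,\quad(1-\sigma)^2 .
\end{equation}

To exploit (\ref{small}) we separate the variables in functions of $\sigma=s_i(x)/g_i(y)$ by the Mellin transform, as in the theory of double operator integrals \cite{BS}. A {\it symbol of frequency $\tau\in\R$ and index $i$} is a function on $\R^k$ of the form
\[
A(s)=c(\sgn s_1,\dots,\sgn s_k)\,|s_i|^{\I\tau},\qquad|c|\le1,
\]
with the convention $0^{\I\tau}=1$.

For $|\varphi|\le\psi$ let $T_i\varphi(x)$ be the part of the integral $\cK\varphi(x)$ that comes from those $y$ for which $i$ is the first index with $\sgn g_i(y)\ne\sgn s_i(x)$. Finally, let $w$ be the sum of the unit mass at $0$ and the measure $\tau\,d\tau/(2\sinh\pi\tau)$ on $\R$.

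\begin{lemma}\label{signs}
For $|\varphi|\le\psi$ and $1\le i\le k$,
\begin{equation}\label{repr}
T_i\varphi=\int\sum_{a\in\{-1,0,1\}^i}A_{a,\tau}(s)\,B_{a,\tau}\;dw(\tau).
\end{equation}
Here the $A_{a,\tau}$ are symbols of frequency $\tau$ and index $i$, independent of the model, and for fixed $\tau$ at most one of them is nonzero at each point. The $B_{a,\tau}$ are universal and satisfy $\sum_a\|B_{a,\tau}\|_\nu^2\le C\delta^2/k^2$. In particular $\|T_i\varphi\|_\nu\le C\delta/k$.
\end{lemma}

\begin{proof}
Let $\chi_a(s)$ be the indicator of the event $(\sgn s_1,\dots,\sgn s_i)=a$. Let $\varphi_a$ be the restriction of $\varphi$ to the set where $\sgn g_j=a_j$ for $j<i$ and $\sgn g_i\ne a_i$. Then $T_i\varphi=\sum_a\chi_a(s)\cK\varphi_a$ and $\sum_a|\varphi_a|^2\le2\psi$.

If $\chi_a(s(x))\varphi_a(y)\ne0$, then $\sigma=s_i(x)/g_i(y)\le0$. For such $\sigma$,
\[
1=(1-\sigma)-(1-\sigma)^2\,\frac{|\sigma|}{(1+|\sigma|)^2}.
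\]
The last fraction vanishes at $\sigma=0$. For $\sigma\ne0$, Mellin inversion of the beta integral $\int_0^\infty v^{\I\tau}(1+v)^{-2}dv=\pi\tau/\sinh\pi\tau$ gives
\[
\frac{|\sigma|}{(1+|\sigma|)^2}=\int_\R|\sigma|^{\I\tau}\,\frac{\tau\,d\tau}{2\sinh\pi\tau}.
\]
Insert these identities in the integral $\cK\varphi_a$. This proves (\ref{repr}) with $A_{a,0}=\chi_a$ and $B_{a,0}=\cK_i^{1-\sigma}\varphi_a$ and, for $\tau\ne0$,
\[
A_{a,\tau}=\chi_a\,\one_{\{s_i\ne0\}}\,|s_i|^{\I\tau},\qquad
B_{a,\tau}=-\cK_i^{(1-\sigma)^2}\big(|g_i|^{-\I\tau}\varphi_a\big).
\]
By (\ref{small}) and (\ref{good}), $\sum_a\|B_{a,\tau}\|_\nu^2\le18\|b_i\psi\|^2\le C\delta^2/k^2$. The last assertion follows from Minkowski's inequality, since $|\sum_aA_{a,\tau}B_{a,\tau}|^2\le\sum_a|B_{a,\tau}|^2$.
\end{proof}

\begin{lemma}\label{symbols}
Every symbol $A$ of frequency $\tau$ satisfies
\[
\big\|A(s)\xi_0-\cK\big(A(g)\psi\big)\big\|_\nu\le C(1+|\tau|)\,\delta .
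\]
\end{lemma}

\begin{proof}
Since $\xi_0=\cK(1-\psi)+\cK\psi$, we have
\begin{equation}\label{split}
A(s)\xi_0-\cK(A(g)\psi)=A(s)\,\cK(1-\psi)+\sum_{i=1}^k\Big(A(s)\,T_i\psi-T_i(A(g)\psi)\Big)+R,
\end{equation}
where $R$ collects the points at which all the signs agree:
\[
R(x)=\int_{\{\sgn g(y)=\sgn s(x)\}}\cK(x,y)\,\big(A(s(x))-A(g(y))\big)\,\psi(y)\,d\gamma(y).
\]
By (\ref{good}) and Lemma \ref{signs}, the terms other than $R$ have total norm at most $C\delta$.

Let $l$ be the index of $A$. Wherever $\psi(y)\ne0$ in the integral for $R$, the ratio $\sigma=s_l(x)/g_l(y)$ is positive and $A(s)-A(g)=A(g)(\sigma^{\I\tau}-1)$. With $\sigma=e^v$,
\[
\frac{\sigma(\sigma^{\I\tau}-1)}{1-\sigma^2}=-\frac\I2\,\frac v{\sinh v}\int_0^\tau e^{\I tv}\,dt .
\]
The function $v/\sinh v$ is the Fourier transform of the probability density $\frac\pi4\cosh^{-2}(\pi t/2)$. So there is a complex measure $\mu_\tau$, of total variation at most $|\tau|/2$, such that
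\[
\sigma^{\I\tau}-1=(1-\sigma)\sigma^{\I\tau}-(1-\sigma)+(1-\sigma^2)\int\sigma^{\I t}\,d\mu_\tau(t),\qquad\sigma>0 .
\]
Thus $R$ is a superposition, with total weight at most $2+|\tau|/2$, of functions
\[
\sum_{a\in\{-1,1\}^k}\one_{\{\sgn s=a\}}\,|s_l|^{\I t}\;
\cK_l^q\Big(|g_l|^{-\I t}A(g)\,\psi\,\one_{\{\sgn g=a\}}\Big),
\]
where $q=1-\sigma$ or $q=1-\sigma^2$. The sets $\{\sgn s=a\}$ are disjoint, and so are the sets $\{\sgn g=a\}$. By (\ref{small}), each of these functions has norm at most $3\|b_l\psi\|\le C\delta$.
\end{proof}

\subsection{The second order estimate}

Lemma \ref{symbols} already shows that the mass of $G$ is determined up to $C\delta$. The sharp order $\delta^2$ is obtained by applying the lemma a second time, inside its own error term.

\begin{prop}\label{second}
Let $F$ be a function on $\R^k$ with values in $[0,1]$ that depends only on the signs of the coordinates. In every model,
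\[
\Big|\int_XF(s)\,\xi_0^2\,d\nu-\int F(g)\,d\gamma\Big|\le C\,\frac{k^{3/2}d\log(d+1)}{\sqrt M}.
\]
\end{prop}

\begin{proof}
The function $F$ is a symbol of frequency $0$, and for it the term $R$ in (\ref{split}) vanishes. Multiplying (\ref{split}) by $\xi_0$ gives
\begin{equation}\label{square}
F(s)\xi_0^2=\xi_0\,\cK(F(g)\psi)+F(s)\xi_0\,\cK(1-\psi)
+\sum_{i=1}^k\Big(F(s)\xi_0\,T_i\psi-\xi_0\,T_i(F(g)\psi)\Big).
\end{equation}
The product of a symbol with $F$ is a symbol of the same frequency and index. Hence each of the last $2k$ terms has the form
\[
\int\sum_aA_{a,\tau}(s)\,\xi_0\,B_{a,\tau}\,dw(\tau),
\]
with $A_{a,\tau}$ and $B_{a,\tau}$ as in the statement of Lemma \ref{signs}.

In these terms replace $A_{a,\tau}(s)\xi_0$ by $\cK(A_{a,\tau}(g)\psi)$, and in the second term of (\ref{square}) replace $F(s)\xi_0$ by $\cK(F(g)\psi)$. The right side becomes a linear combination of products of a universal function with some $\xi_\beta$. Its integral $J$ is therefore the same in all models.

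We estimate in $L^1(\nu)$ the error made by these replacements. For the second term it is at most $C\delta\cdot\|1-\psi\|\le C\delta^2$. For the others, fix $\tau$. For every choice of signs the function $\sum_a\pm A_{a,\tau}$ is a symbol of frequency $\tau$. Apply Lemma \ref{symbols} to it, square, and average over the signs:
\[
\sum_a\big\|A_{a,\tau}(s)\xi_0-\cK(A_{a,\tau}(g)\psi)\big\|_\nu^2\le C(1+|\tau|)^2\delta^2 .
\]
By the Cauchy--Schwarz inequality, each of the $2k$ terms is changed by at most
\[
C\int(1+|\tau|)\,\delta\cdot\frac\delta k\;dw(\tau)\le\frac{C\delta^2}k .
\]
Thus $|\int F(s)\xi_0^2\,d\nu-J|\le C\delta^2$ in every model, including the Gaussian one. Since $\theta\le C\log(d+1)/\sqrt M$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) If $N<16d$, then $\eps_N\ge1$ and there is nothing to prove. Otherwise put $M=\lfloor N/2\rfloor-2d$, so that $M\ge N/4\ge2d$. The measure $\nu$ gives a model with $s=g$ and $\xi_0=1$. Apply Proposition \ref{second} to the function $F$ for which $F(g)=\one_G$.

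(b) We use the standard duality for moment problems \cite{Isii,KS}. Let $\mathcal C$ be the convex cone of vectors $\mathbf y$ of moments up to order $N$ of positive measures, and let $\Psi(\mathbf y)$ be the supremum of $\nu(G)$ over the measures with moments $\mathbf y$. The function $\Psi$ is finite, concave and positively homogeneous on $\mathcal C$.

The moment vector $\mathbf y^*$ of $\gamma$ is interior to $\mathcal C$, since otherwise some nonzero nonnegative polynomial would have Gaussian mean zero. Hence $\Psi$ has a linear majorant on $\mathcal C$ that agrees with it at $\mathbf y^*$. This majorant is integration of a polynomial $P_+\in\R[x]_N$. Testing on Dirac masses gives $P_+\ge\one_G$, while $\int P_+\,d\gamma=\Psi(\mathbf y^*)\le\gamma(G)+\eps_N$ by (a). The same argument for the complement of $G$ gives $1-P_-$. It remains to double $C_0$.
\end{proof}

\section{Finite determinateness}

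The polynomials of Theorem \ref{main} bound the indicator at every point. They can therefore be integrated against any density, and the estimate passes from $\gamma$ to the measures that it dominates.

\subsection{Gaussian weights}

\begin{thm}\label{densities}
Let $0\le\rho\le1$ be a Borel function on $\R^n$, and let $\nu$ be a positive measure with finite moments up to order $N$. Put
\[
\eta^2=\sum_{|\alpha|\le N}\Big(\int H_\alpha\,d\nu-\int H_\alpha\,\rho\,d\gamma\Big)^2 .
\]
If $\eps_N\le1$, then for every $G\in\cS(k,d)$,
\[
\Big|\nu(G)-\int_G\rho\,d\gamma\Big|\le\eps_N+3^{N+1}\eta .
\]
\end{thm}

\begin{proof}
Let $P_\pm$ be as in Theorem \ref{main}. Then
\[
\nu(G)\le\int P_+\,d\nu\le\int P_+\,\rho\,d\gamma+\eta\|P_+\|\le\int_G\rho\,d\gamma+\eps_N+\eta\|P_+\|,
\]
and $P_-$ gives the corresponding lower bound. By (\ref{hyper}) and H\"older's inequality, $\|P\|\le3^N\|P\|_{L^1(\gamma)}$ on $\R[x]_N$. The polynomials $P_+$ and $1-P_-$ are nonnegative with mean at most $2$, so $\|P_\pm\|\le3^{N+1}$.
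\end{proof}

After division by a constant, this applies to the measure $\exp(p(x))\,dx$ on any Borel set on which $p(x)+|x|^2/2$ is bounded above. No assumption other than positivity is made on the competing measure $\nu$. For example, if $G\in\cS(k,d)$, then every positive measure with the moments of $\one_G\,d\gamma$ up to order $N$ has mass at most $\eps_N$ outside $G$.

\subsection{Bounded support}

\begin{thm}\label{ball}
Let $\mu$ be the uniform probability measure on $Y$, where $Y$ is the closed unit ball or the unit sphere of $\R^n$. After enlarging $C_0$, for every $G\in\cS(k,d)$ there are $P_\pm\in\R[x]_N$ with $P_-\le\one_G\le P_+$ on $Y$ and $\int(P_+-P_-)\,d\mu\le\eps_N$.

Consequently, if $0\le\rho\le1$ and a positive measure $\nu$ on $Y$ has the moments of $\rho\,d\mu$ up to order $N$, then $|\nu(G)-\int_G\rho\,d\mu|\le\eps_N$.
\end{thm}

\begin{proof}
Consider the ball. If $z$ is a standard Gaussian vector in $\R^{n+2}$, then $x=(z_1,\dots,z_n)/|z|$ has law $\mu$. For $g\in\R[x]_d$ we can write $|z|^dg(x)=p(z)+|z|q(z)$ with polynomials $p,q$ of degrees at most $d$ and $d-1$. The sign of this expression is determined by the signs of $p$, $q$ and $p^2-|z|^2q^2$. So, away from $z=0$, the preimage of $G$ coincides with a set of the class $\cS(3k,2d)$.

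Apply Theorem \ref{main} to this set, and average the resulting polynomials over the fibers
\[
z=r\,\big(x,\sqrt{1-|x|^2}\cos v,\sqrt{1-|x|^2}\sin v\big),
\]
where $r$ has the law of $|z|$ and $v$ is uniform and independent of $r$. Odd powers of the square root disappear, so the averages are polynomials in $x$ of degree at most $N$. The inequalities and the integrals are preserved.

For the sphere take $z\in\R^n$ and $x=z/|z|$, and average over $r$ only. The last assertion holds because both masses lie between $\int P_-\,\rho\,d\mu$ and $\int P_+\,\rho\,d\mu$.
\end{proof}

\subsection{Non algebraic shapes}

Let $\mu$ be the Gaussian measure on $Y=\R^n$, or the uniform probability measure on the unit ball $Y$. Suppose that we know the moments up to order $N$ of $\one_E\,d\mu$, where $E\subset Y$ is an arbitrary Borel set. Choose any positive measure $\nu$ on $Y$ with these moments, for instance a finitely atomic one \cite{BT}.

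\begin{corollary}\label{shapes}
Let $G^*\in\cS(k,d)$ minimize $\mu(G)-2\nu(G)$ over $\cS(k,d)$ to within $\eps_N$. Then
\[
\mu(G^*\triangle E)\le\inf_{G\in\cS(k,d)}\mu(G\triangle E)+5\eps_N .
\]
\end{corollary}

\begin{proof}
We may assume that $\eps_N\le1$. We have $\mu(G\triangle E)-\mu(E)=\mu(G)-2\mu(G\cap E)$. By Theorem \ref{densities} or Theorem \ref{ball}, this differs from $\mu(G)-2\nu(G)$ by at most $2\eps_N$, for all $G\in\cS(k,d)$.
\end{proof}

\subsection{Semidefinite relaxations}

Let $g\in\R[x]_d$ be non constant and let $G=\{g\ge0\}$. The hierarchy of \cite{HLS,Las} bounds $\gamma(G)$ from above by the value $v_r$ of the following semidefinite program. Maximize $\ell_1(1)$ over pairs of linear functionals on $\R[x]_{2r}$ such that $\ell_1+\ell_2$ is integration against $\gamma$ and
\[
\ell_1(q^2)\ge0,\qquad\ell_2(q^2)\ge0,\qquad\ell_1(gq^2)\ge0,
\]
whenever the argument has degree at most $2r$. The functionals need not come from measures on $\R^n$, but they do give a model.

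\begin{thm}\label{sdp}
In every dimension,
\[
0\le v_r-\gamma(G)\le C\,\frac{d\log(d+1)}{\sqrt r}.
\]
\end{thm}

\begin{proof}
The restrictions of $\gamma$ to $G$ and to its complement are feasible, which gives the lower bound. Since $v_r\le1$, we may assume that $r\ge6d$. Put $M=r-3d$, so that $M\ge r/2\ge2d$.

Let $(\ell_1,\ell_2)$ be feasible, and let $\ell$ be one of the two functionals. Let $\mathcal H$ be the quotient of $\R[x]_{M+2d}$ by the null space of the form $\langle p,q\rangle=\ell(pq)$. If $\ell(p^2)=0$, then $\ell(gpq)=0$ for all $q\in\R[x]_{M+2d}$, by the Cauchy--Schwarz inequality on $\R[x]_r$. So $\langle Sp,q\rangle=\ell(gpq)$ defines a symmetric operator $S$ on $\mathcal H$. It satisfies $S^pH_\alpha=g^pH_\alpha$ for $p\le2$ and $|\alpha|<M$.

Choose an orthonormal basis of eigenvectors $e$ of $S$, with eigenvalues $s(e)$, and put $\xi_\alpha(e)=\langle H_\alpha,e\rangle$. Then
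\[
\sum_es(e)^p\,\xi_\alpha(e)\,\xi_\beta(e)=\langle S^pH_\alpha,H_\beta\rangle=\ell(g^pH_\alpha H_\beta),\qquad0\le p\le4 .
\]
The disjoint union of the two bases, with counting measure $\nu$, is therefore a model with $k=1$. For $\ell=\ell_1$ the operator $S$ is positive semidefinite. Hence
\[
\ell_1(1)\le\int\one_{\{s\ge0\}}\,\xi_0^2\,d\nu ,
\]
and Proposition \ref{second} concludes the proof.
\end{proof}

\section{Examples}

The first example shows that Theorem \ref{main} is sharp for $k=1$, apart from the logarithm.

\begin{example}
Let $N\ge2$ and $p=\lfloor N/2\rfloor+1$. The Gauss--Hermite quadrature with $p$ nodes is a probability measure with Gaussian moments up to order $N$. Let $\nu$ be its product with the Gaussian measure in the variables $x_2,\dots,x_n$.

The nodes are zeros of a solution of $u''+(p+\frac12-\frac{x^2}4)u=0$. By Sturm's comparison theorem they are at least $\pi/\sqrt{p+1/2}$ apart. So the interval $[-2,2]$ contains at most $3\sqrt N$ nodes, and by Chebyshev's inequality they carry at least $3/4$ of the mass.

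Let $g(x_1)$ be a nonzero polynomial of degree at most $d$ that vanishes at the $d$ heaviest of these nodes, or at all of them if there are fewer than $d$. Then $\gamma\{g=0\}=0$, whereas $\nu\{g=0\}\ge\frac14\min(1,d/\sqrt N)$. Hence one of the sets $G=\{g>0\}$ and $G=\{g<0\}$ satisfies
\[
\gamma(G)-\nu(G)\ge\frac18\min\Big(1,\frac d{\sqrt N}\Big).
\]
\end{example}

\begin{example}
Let $Z$ be a random vector with standard normal coordinates, any $N$ of which are independent. Its moments up to order $N$ are Gaussian. Apply Theorem \ref{main} to the sets $\{g\le c\}$, $c\in\R$. With $N$ as in (\ref{order}), the distribution function of $g(Z)$ is uniformly within $\eps$ of the one obtained from fully independent coordinates, for every $g\in\R[x]_d$. Taking instead $d=1$, we see that $N=Ck^3/\eps^2$ suffices for every Boolean function of $k$ half-spaces.
\end{example}

\begin{example}
A spherical $N$-design is a finite subset of the unit sphere on which every polynomial of degree at most $N$ has its correct average. By Theorem \ref{ball}, the proportion of its points that lie in a set $G\in\cS(k,d)$ is within $\eps_N$ of the normalized area of $G$. In particular, in any dimension $n\ge2$, a hypersurface of degree $d$ that does not contain the sphere passes through at most a proportion $Cd\log(d+1)/\sqrt N$ of the points.
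\end{example}

\end{document}
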